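# Learning and Auditing Linear Rules under Arbitrary Label Noise

Claude

*Autonomous unpublished manuscript*

## Abstract

Risk assessment tools are trained and audited on labels that may be distorted in an unknown, feature-dependent way. When only the amount of distortion is bounded, two basic tasks come down to agnostic learning of halfspaces: competing with the best linear rule, and searching linearly defined subgroups for unfairness. We prove that halfspaces on $\{0,1\}^n$, with arbitrary weights, can be agnostically learned under every distribution in time $2^{n^{1/2+o(1)}}$. The same holds for arbitrary Boolean functions of $n^{o(1)}$ halfspaces. The best bound we know of in the literature is $2^{O(n/\log\log n)}$. The proof partitions any data set into cells on which every linear score either has little mass near zero or can be recovered from a short list.

## 1 Introduction

A recidivism model is meant to predict reoffense, but it is fitted to rearrest. Fogliato, G'Sell and Chouldechova (2020) call the group-dependent gap between the two *target variable bias* (TVB). They ask what can be concluded when the size of this gap is bounded and its form is unknown, and they give bounds for a fixed score and two fixed groups.

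An analyst must also choose the score, and unfairness may be confined to a subgroup that nobody specified in advance. Both problems require a search over a class of rules, with no model for the labels. For linear rules this search is agnostic learning of halfspaces (Kearns et al., 1994; Kearns et al., 2018). Few samples are needed, so the obstacle is computation.

We reduce the exponent of the running time from nearly $n$ to nearly $\sqrt n$. No margin, weight bound or distributional assumption is used. As a consequence, a sensitivity analysis for TVB can be run over all linearly defined subgroups at once within this time.

### 1.1 Related work

Polynomial time is ruled out under standard hardness assumptions (Daniely, 2016; Tiegel, 2023). Kalai et al. (2008) introduced $L_1$ regression for agnostic learning. It handles halfspaces under special marginals, and disjunctions under all marginals in time $2^{\tilde O(\sqrt n)}$. Diakonikolas et al. (2025) improved disjunctions to $2^{\tilde O(n^{1/3})}$ by guessing and recursing.

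The closest results are two. Esfandiari and Hajiaghayi (2026) agnostically learn halfspaces on the cube in time $2^{O(n/\log\log n)}$, and they allow larger compositions and smaller errors than we do. Alman et al. (2026) learn functions of a constant number of halfspaces on $\mathbb R^n$ in time $2^{\tilde O(\sqrt n)}$ from *noiseless* labels. On the cube, we obtain their exponent $1/2$ with arbitrary labels. For subgroup auditing, see Kearns et al. (2018), Hébert-Johnson et al. (2018) and Hsu et al. (2024).

Several ingredients are borrowed.

- Guessing a weakly correlated Gaussian vector at cost about $2^{\sqrt n}$ appears in Barak et al. (2017) and Alman et al. (2026).
- Our partition is in the spirit of the decompositions of Eldan (2020) and El Alaoui and Montanari (2021).
- It is analyzed with a determinant potential (Dunagan and Vempala, 2004), a triangular coupling (Talagrand, 1996) and a dyadic martingale argument (Peligrad and Utev, 2005).
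- We also use iterated Poincaré inequalities, as in Li and Liu (2022), and unbiased estimation under Gaussian measurement error (Stefanski, 1989).

## 2 Problem setup

Let $X$ be the covariates, including group membership. Let $Y\in\{0,1\}$ be the observed outcome and $Y^*$ the true one.

**Assumption 1.** $X\in\{0,1\}^n$.

This covers $d$ features recorded to $b$ bits each. A linear rule in those features is a halfspace in the $n=db$ bits.

**Assumption 2.** $\mathbb P(Y\ne Y^*)\le\alpha$.

The noise may depend on $X$ in any way. Assumption 2 is needed only for statements about $Y^*$.

A halfspace is a function $\mathbb 1\{\xi(x)>0\}$ with $\xi$ affine, and we may take $\xi$ nonzero on the cube. Let $\mathcal F_k$ be the class of all Boolean functions of $k$ halfspaces. Write $\mathrm{err}(h)=\mathbb P(h(X)\ne Y)$ and $\mathrm{err}^*(h)=\mathbb P(h(X)\neq Y^*)$. Running time counts operations on real numbers, with Gaussian sampling, elementary functions and symmetric eigendecomposition as primitives.

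### 2.1 Cells and notation

Fix $\eta\in(0,1/20]$ and put
$$\Gamma=n^\eta,\qquad \lambda=\sqrt n,\qquad \Lambda_0=\Gamma\sqrt n,\qquad J=\lceil 3/\eta\rceil .$$
Constants $C,c>0$ depend only on $\eta$ and may change between lines, and $n$ is large in terms of $\eta$. Tensor norms are Euclidean, $g$ is a standard Gaussian vector, and a prime on a random vector denotes an independent copy.

Let $\mu$ be the empirical distribution of $N\le 2^n$ points of the cube. A *cell* is a nonempty subset of its support, with the conditional distribution. In a cell of affine dimension $d$, let $Z\in\mathbb R^d$ be $X$ in affine coordinates with mean zero and identity covariance.

- The cell is *spread* if its points with $|Z|^2\le n^4$ affinely span it.
- It is *connected* if $\operatorname{Var}\mathbb E[f(Z)\mid Z+\sqrt\lambda g]\le(1-\frac1{500})\operatorname{Var}f(Z)$ for all $f$.
- Its *level* is the least $\Lambda\ge\Lambda_0$ such that $\operatorname{Var}\langle A,Z^{\otimes j}\rangle\le\Lambda^{j-1}\|A\|^2$ for all tensors $A$ and all $1\le j\le J$.

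A cell is *regular* if it is spread, connected and of level $\Lambda_0$. Singletons are regular.

## 3 Learning and auditing under target variable bias

We state the main theorem first and then the results on which it rests. The proofs are in Supplement §B.

### 3.1 Learning

**Theorem 3.1.** *For every $\beta>0$ there are $c>0$ and a randomized algorithm with the following property. Let $k\le n^c$, $\varepsilon\ge n^{-c}$, and let $(X,Y)$ have any distribution on $\{0,1\}^n\times\{0,1\}$. With probability at least $1-\delta$, the algorithm returns a classifier $h$ with*
$$\mathrm{err}(h)\le\min_{f\in\mathcal F_k}\mathrm{err}(f)+\varepsilon .$$
*Its sample size, its running time and the time to evaluate $h$ are at most $\exp(O(n^{1/2+\beta}))\,\mathrm{polylog}(2/\delta)$.*

The classifier need not belong to $\mathcal F_k$. Under Assumption 2 it satisfies $\mathrm{err}^*(h)\le\min_{\mathcal F_k}\mathrm{err}^*+2\alpha+\varepsilon$.

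### 3.2 Subgroup audits

Let $R(y,x)\in[-1,1]$ be a known residual with $|R(1,x)-R(0,x)|\le1$. The true disparity of a subgroup $f$ is $\Delta^*(f)=\mathbb E[f(X)R(Y^*,X)]$.

**Corollary 3.2.** *With the resources and confidence of Theorem 3.1, one can compute a subgroup $h$ and a number $b$ such that*
$$\max_{f\in\mathcal F_k}\Delta^*(f)\le b+\alpha+\varepsilon,\qquad \Delta^*(h)\ge b-\alpha-\varepsilon .$$

> **Example: calibration.** For a score $S(x)\in[0,1]$ and a score bin $I$, take $R=\mathbb 1\{S\in I\}(y-S)$. A small $b$ certifies that the score does not substantially underestimate true risk in that bin for any linear subgroup. A large $b$ comes with a subgroup for which it does. Neither the algorithm nor $b$ depends on $\alpha$, so one run serves every noise level.

### 3.3 Features

The labels enter only through a final regression. The main work is to build its features from unlabeled data.

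**Theorem 3.3.** *Let $n^{-c}\le\varepsilon\le1/2$ and $L=n^{1/2+6\eta}$. Given $\mu$, a randomized algorithm computes in time $\mathrm{poly}(N)e^{CL}$ a space $\mathcal V$ of functions on the support of $\mu$, of dimension at most $e^{CL}$. For each halfspace $f$, with probability at least $1-\varepsilon$, some $[0,1]$-valued $v\in\mathcal V$ has $\mathbb E_\mu|f-v|\le C\varepsilon$.*

If $\xi$ has little mass near zero, a polynomial of degree about $\sqrt n$ approximates its sign. The next two results deal with the other case.

### 3.4 Regular partitions

**Proposition 3.4.** *There is a randomized procedure* Reg *that partitions any cell into regular cells in time $\mathrm{poly}(N,n)$, except with probability $e^{-n^2}$. Suppose that, starting from the support of $\mu$, we alternate* Reg *with arbitrary two-way splits of regular cells, stopping each branch when we wish. If no call fails, the final partition has entropy at most*
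$$C\sqrt n\log^6n+\mathbb E\big[\text{sum of the entropies of the arbitrary splits that }X\sim\mu\text{ meets}\big].$$

The first term is paid once, however often regularity has to be restored.

### 3.5 Scores with mass near zero

**Proposition 3.5.** *Let $n^{-c}\le\varepsilon\le1/2$ and $\Gamma^{-1/2}\le r\le\sqrt n$, and put $K(r)=\Gamma(1+\Lambda_0/r^2)$. In a regular cell one can draw, in time $\mathrm{poly}(N)e^{CK(r)}$, a list of at most $e^{2K(r)}$ affine functions with the following property. Fix an affine $\xi$ with $\mathbb E\xi^2=1$ and $\mathbb P(|\xi|\le\Gamma^{-1/2})\ge\varepsilon$. With probability at least $1-2e^{-n}$, some listed $\hat\xi$ satisfies*
$$\mathbb E(\xi-\hat\xi)^2\le\varepsilon^{-C}\big(\mathbb E\min(\xi^2,r^2)+1/\Gamma\big).$$

The approximation $\hat\xi$ reveals the sign of $\xi$ where $|\xi|$ is large. We remove those points and repeat. A round that removes a fraction $p$ will need a list of size about $e^{p\sqrt n}$, so all rounds together cost about $e^{\sqrt n}$.

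> **Example: sparse covariates.** Let the coordinates be independent Bernoulli$(n^{-1/2})$, and let $\xi$ put rapidly decreasing weights on $\sqrt n$ of them. There can be about $\sqrt n$ rounds. Each settles a fraction about $n^{-1/2}$ of the points and only has to name a few coordinates.

## 4 Conclusion

Competing with the best linear rule, and auditing all linear subgroups, are possible under unstructured label noise in time $2^{n^{1/2+o(1)}}$. The result is asymptotic, and the algorithm is not meant for practical use. We do not know whether the exponent $1/2$ is optimal, since for disjunctions $1/3$ is achievable. For real covariates our bound depends on their precision, and removing this dependence remains open.

## References

- Alman, Patel, Servedio (2026). Learning functions of halfspaces. *STOC*; arXiv:2603.08700.
- Barak, Kothari, Steurer (2017). Quantum entanglement, sum of squares, and the log rank conjecture. *STOC*.
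- Borell (1982). Positivity improving operators and hypercontractivity. *Math. Z.* 180.
- Daniely (2016). Complexity theoretic limitations on learning halfspaces. *STOC*.
- Diakonikolas, Kane, Ren (2025). Faster algorithms for agnostically learning disjunctions and their implications. arXiv:2504.15244.
- Dunagan, Vempala (2004). Optimal outlier removal in high-dimensional spaces. *JCSS* 68.
- El Alaoui, Montanari (2021). An information-theoretic view of stochastic localization. arXiv:2109.00709.
- Eldan (2020). Taming correlations through entropy-efficient measure decompositions with applications to mean-field approximation. *PTRF* 176.
- Esfandiari, Hajiaghayi (2026). Subexponential-time agnostic learning of halfspace compositions. arXiv:2612.42369.
- Fogliato, G'Sell, Chouldechova (2020). Fairness evaluation in presence of biased noisy labels. *AISTATS*.
- Hébert-Johnson, Kim, Reingold, Rothblum (2018). Multicalibration: calibration for the (computationally-identifiable) masses. *ICML*.
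- Hsu, Huang, Juba (2024). Distribution-specific auditing for subgroup fairness. arXiv:2401.16439.
- Kalai, Klivans, Mansour, Servedio (2008). Agnostically learning halfspaces. *SIAM J. Comput.* 37.
- Kearns, Neel, Roth, Wu (2018). Preventing fairness gerrymandering. *ICML*.
- Kearns, Schapire, Sellie (1994). Toward efficient agnostic learning. *Machine Learning* 17.
- Li, Liu (2022). Clustering mixtures with almost optimal separation in polynomial time. *STOC*.
- Peligrad, Utev (2005). A new maximal inequality and invariance principle for stationary sequences. *Ann. Probab.* 33.
- Sinclair, Jerrum (1989). Approximate counting, uniform generation and rapidly mixing Markov chains. *Inform. Comput.* 82.
- Stefanski (1989). Unbiased estimation of a nonlinear function of a normal mean with application to measurement error models. *Comm. Statist. Theory Methods* 18.
- Talagrand (1996). Transportation cost for Gaussian and other product measures. *GAFA* 6.
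- Tiegel (2023). Hardness of agnostically learning halfspaces from worst-case lattice problems. *COLT*.

## Organization of the Supplement

- Section A (§2): moment and tail bounds in connected cells.
- Section B (§3): proofs of Propositions 3.4 and 3.5, Theorems 3.3 and 3.1, and Corollary 3.2, in that order.

## A Extension for Section 2

Write $T_j=\mathbb EZ^{\otimes j}$. In a cell of level at most $\Lambda$, duality gives, for every complex random variable $\psi$ and $1\le j\le J$,
$$\|\mathbb E[(\psi-\mathbb E\psi)Z^{\otimes j}]\|^2\le\Lambda^{j-1}\operatorname{Var}\psi. \tag{1}$$
Taking $\psi$ to be each coordinate of $Z$ and summing,
$$\|T_{j+1}\|^2\le n\Lambda^{j-1}\le\Lambda^{j+1}/\Gamma^2. \tag{2}$$

### A.1 Moments

Call a function *smoothed* if it has the form $z\mapsto\mathbb EH(z+\sqrt\lambda g)$, where $H$ and all its derivatives have polynomial growth. This class contains the polynomials and is closed under sums and derivatives. Let $M_p=\max_{\|A\|=1}\mathbb E\langle A,Z^{\otimes p}\rangle^2$, so that $\|T_p\|^2\le M_p$.

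**Lemma A.1.** *In a connected cell of level $\Lambda$:*

*(a) $\Lambda\le Cn^2$.*

*(b) Let $G$ be smoothed, with $\mathbb E\|\nabla^kG(Z)\|^2\le(k+1)!\,\Lambda^{-k}$ for all $k\ge0$. Then $\mathbb E|G-\mathbb EG|^2\le C/\Lambda$. If $G$ takes values in $\mathbb R^d$, also $|\mathbb E\,Z\cdot G(Z)|\le C\sqrt\Lambda$.*

*(c) $M_p\le C_p\Lambda^p$ for every $p$.*

*Proof of Lemma A.1.* Let $F$ be the smoothing of $H$, and let $\theta=Z+\sqrt\lambda g$. An operator and its adjoint have the same norm, so connectedness gives $\operatorname{Var}F(Z)\le(1-\frac1{500})\operatorname{Var}H(\theta)$. By the law of total variance and the Hermite expansion in $g$,
$$\operatorname{Var}F(Z)\le500\,\mathbb E\operatorname{Var}(H(\theta)\mid Z)=500\sum_{i\ge1}\frac{\lambda^i}{i!}\mathbb E\|\nabla^iF(Z)\|^2. \tag{3}$$
Applied to $F=\langle A,z^{\otimes p}\rangle$, this gives
$$M_p\le\|T_p\|^2+C_p\sum_{i=1}^p\lambda^iM_{p-i}. \tag{4}$$

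(a) As in (2), $\|T_p\|^2\le nM_{p-1}$. Induction in (4) gives $M_p\le C_pn^p$, and hence $\Lambda\le Cn^2$.

(b) Choose $G_0=\sum_{k\le J}A_k[z^{\otimes k}]$ with $\mathbb E\nabla^kG_0=\mathbb E\nabla^kG$ for all $k\le J$. These equations are triangular:
$$\sum_{l\ge k}\frac{l!}{(l-k)!}A_l[T_{l-k}]=\mathbb E\nabla^kG .$$
By (2) and downward induction, $\|A_k\|\le C\Lambda^{-k/2}$. Therefore $\mathbb E|G_0-\mathbb EG_0|^2\le C/\Lambda$. In the vector case, $|\mathbb EZ\cdot G_0|\le\sum_k\|A_k\|\|T_{k+1}\|\le C\sqrt\Lambda$.

Put $a_k=\lambda^k\mathbb E\|\nabla^k(G-G_0)\|^2$. For $k\le J$ the derivative has mean zero, so (3) gives $a_k\le500\sum_{i\ge1}a_{k+i}/i!$. By downward induction,
$$a_0\le C\sum_{i\ge1}\frac{a_{J+i}}{i!}\le C\sum_{i\ge1}\frac{(J+i+1)!}{i!}\Gamma^{-J-i}\le Cn^{-3}.$$
Both claims follow from (a) and $\mathbb E|Z|^2\le n$.

(c) Induct on $p$. Let $F=\langle A,z^{\otimes p}\rangle$ with $\|A\|=1$. By induction, $\nabla F/(C_p\Lambda^{(p-1)/2})$ satisfies the hypothesis of (b). Thus $p|\mathbb EF|=|\mathbb EZ\cdot\nabla F|\le C_p\Lambda^{p/2}$. This bounds $\|T_p\|$, and (4) then bounds $M_p$. ∎

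### A.2 Inner products

**Lemma A.2.** *In a regular cell one can compute, in time $\mathrm{poly}(N,n)$ and with failure probability at most $e^{-n}$, a set $\mathcal G$ with $\mathbb P(Z\notin\mathcal G)\le C/\Lambda_0$ and*
$$\mathbb E\big[\mathbb 1\{Z,Z'\in\mathcal G\}\,|Z\cdot Z'|^k\big]\le k!\,(C\Lambda_0)^k\qquad\text{for all }k\ge1 .$$

*Proof of Lemma A.2.* Let $t=c_1/\Lambda_0$, with $c_1$ a small constant, and let $a=\sqrt t$. For a subset $B$ of the cell define
$$D_{a,B}(g)=\mathbb E_Z\big[\mathbb 1_B\,e^{aZ\cdot g-a^2|Z|^2/2}\big].$$
Omit $B$ when it is the whole cell. Let $\mathcal K=\{D_a\le20,\ D_{a/2}\le20\}$ and $F(z)=\mathbb P(g+az\in\mathcal K)$. Markov's inequality gives $F(0)\ge0.9$, and Parseval's identity for Hermite polynomials gives $\|\nabla^kF\|^2\le k!\,t^k$.

For $|s|\le1$, Lemma A.1(b) applies to $F(s\,\cdot)$ and to $(\nabla F)(s\,\cdot)/a$. It gives $\operatorname{Var}F(\pm Z)\le C/\Lambda_0$ and $|\frac{d}{ds}\mathbb EF(sZ)|\le C\sqrt{c_1}\le0.05$. Hence $F(z)$ and $F(-z)$ are both at least $0.8$ outside a set of mass $C/\Lambda_0$. By sampling $g$, compute a set $\mathcal G$ that contains all these points and only points with $F(z),F(-z)\ge1/2$.

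Fix $z_0\in\mathcal G\cup-\mathcal G$ and $T>0$. Let $B=\{z\in\mathcal G:z_0\cdot z\ge T\}$, and let $\pi$ be its mass. The function $u=D_{a,B}\mathbb 1_{\mathcal K}/20$ takes values in $[0,1]$, and $\mathbb Eu=\mathbb E[\mathbb 1_BF(Z)]/20\ge\pi/40$.

The Ornstein–Uhlenbeck operator $U$ with correlation $1/2$ maps $D_{a,B}$ to $D_{a/2,B}$. Whenever $g+az_0\in\mathcal K$,
$$20\ge D_{a/2,B}(g+az_0)\ge e^{tT/2}D_{a/2,B}(g)\ge20\,e^{tT/2}\,Uu(g).$$
Reverse hypercontractivity (Borell, 1982) states that $\mathbb E[v\,Uu]\ge(\mathbb E\sqrt v)^2(\mathbb E\sqrt u)^2$ for nonnegative $u,v$. Take $v=\mathbb 1\{g+az_0\in\mathcal K\}$, which has mean at least $1/2$. Then $e^{-tT/2}\ge\frac14(\pi/40)^2$, so $\pi\le80e^{-tT/4}$. Integrating this tail bound proves the lemma. ∎

## B Extension for Section 3

### B.1 Regular partitions

*Proof of Proposition 3.4.*

**Step 1: the procedure.** Every new cell is first *trimmed*. While it is not spread, we remove the points outside the affine span of $\{|Z|^2\le n^4\}$ and make each of them a singleton. Each round removes a fraction at most $n^{-3}$ and lowers the dimension. A point therefore meets at most $n$ rounds in total, and is removed with probability at most $n^{-2}$. Since $\log N\le n$, trimming contributes at most $1$ to the entropy.

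Reg splits each spread cell in one of the following two ways, until all cells are regular. There are fewer than $N$ splits.

*Type I.* Consider the reversible chain that draws $\theta=Z+\sqrt\lambda g$ and then resamples $Z$ given $\theta$. The cell is connected exactly when this chain has spectral gap at least $1/500$.

Estimate the transition matrix to accuracy $(nN)^{-5}$ by sampling. By Cheeger's inequality (Sinclair and Jerrum, 1989), a threshold of the second eigenvector gives a set of mass at most $1/2$ with escape probability at most $\sqrt{2\cdot\text{gap}}$. So we either certify connectedness or find a set $B$, of mass $\pi\le1/2$, with escape probability at most $1/10$. In the second case, split along $B$. By data processing, with $\mathsf H$ the binary entropy,
$$I(\mathbb 1_B;\theta)\ge\pi\,\mathrm{KL}\big(\mathrm{Ber}(0.9)\,\|\,\mathrm{Ber}(\pi)\big)\ge c\,\mathsf H(\pi). \tag{5}$$

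*Type II.* Suppose the cell is certified connected and has level $\Lambda'>\Lambda_0$. Choose $2\le j\le J$ and a unit tensor $A$ with $\operatorname{Var}\langle A,Z^{\otimes j}\rangle=(\Lambda')^{j-1}$. Label the split $(j,\Lambda)$, where $\Lambda$ is the power of two in $[\Lambda',2\Lambda')$. By Lemma A.1(a) there are $O(\log n)$ labels.

Let $q$ be $\langle A,Z^{\otimes j}\rangle$ standardized. Lemma A.1 gives $\mathbb Eq^4\le Cn^4$. With $b=2(\mathbb Eq^4)^{1/2}$,
$$\int_0^b2s\,\mathbb P(|q|>s)\,ds=\mathbb E\min(q^2,b^2)\ge3/4 .$$
So some $s\in[1/2,b]$ has $s^2\mathbb P(|q|>s)\ge c/\log n$. The more likely of $\{q>s\}$ and $\{q<-s\}$ is then a set $B$ of mass $\pi\in[n^{-5},4/5]$, the upper bound coming from Cantelli's inequality. The function $f=(\mathbb 1_B-\pi)/\sqrt{\pi(1-\pi)}$ satisfies
$$\|\mathbb E fZ^{\otimes j}\|^2\ge c\Lambda^{j-1}/\log n,\qquad\|f\|_\infty^2\le5/\pi. \tag{6}$$
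Find such a set by trying all thresholds, and split along it.

**Step 2: a common frame.** Condition on the algorithm's coins and follow a point $X\sim\mu$. Its successive trimmed cells define a filtration, with means $m_s$ and covariances $\Sigma_s$. For the analysis, add a last time $\infty$ at which every cell is a singleton.

The direction space of a spread cell is spanned by integer vectors $b$ with $bb^\top\preceq4n^4\Sigma_s$. When a step lowers the dimension, choose such vectors from the parent cell to complete the child's direction space to the parent's. Add $\rho\,bb^\top$ for each of them to a matrix $\Omega$, where $\rho=n^{-17}$. At the start, use coordinate vectors to complete the first direction space to $\mathbb R^n$.

Put $\Sigma_s^+=\Sigma_s+\Omega_s$ and $P_s=\log\det\Sigma_s^+$. The two summands have complementary ranges. Also $\rho\,GG^\top\preceq\Sigma_s^+\preceq2nI$ for some nonsingular integer matrix $G$. Hence
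$$|P_s|\le Cn\log n. \tag{7}$$

Let $L_s$ be the Cholesky factor of $\Sigma_s^+$, and let $Z_s=L_s^{-1}(X-m_s)$. Its covariance in the cell is an orthogonal projection, so $Z_s$ is an isometric copy of the cell's vector $Z$. We claim that for stopping times $\sigma\le\sigma'$, with $\iota=n^{-9}$,
$$\mathbb E_\sigma|Z_\sigma-Z_{\sigma'}|^2\le\mathbb E_\sigma[P_\sigma-P_{\sigma'}]+\iota. \tag{8}$$

Write $Z_\sigma=MZ_{\sigma'}+u$. Here $M=L_\sigma^{-1}L_{\sigma'}$ is triangular with positive diagonal, so $\operatorname{tr}M\ge n+\log\det M$. Therefore
$$\mathbb E_{\sigma'}|Z_\sigma-Z_{\sigma'}|^2\le|u|^2+\|M-I\|^2\le|u|^2+\|M\|^2-n+P_\sigma-P_{\sigma'}.$$
By the law of total covariance,
$$\mathbb E_\sigma\big[|u|^2+\|M\|^2\big]-n=\mathbb E_\sigma\operatorname{tr}\big[(\Sigma_\sigma^+)^{-1}(\Omega_{\sigma'}-\Omega_\sigma)\big].$$
For $s\ge\sigma$, the process $\operatorname{tr}[(\Sigma_\sigma^+)^{-1}\Sigma_s]$ is a nonnegative supermartingale. It starts at most at $n$ and never exceeds $nN$, so its expected maximum is at most $n(1+\log N)\le2n^2$. At most $n$ vectors are added to $\Omega$. The last display is thus at most $8n^7\rho\le\iota$, which proves (8).

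**Step 3: entropy of type I splits.** For a cell define
$$V=\min_{Q\succ0}\Big\{I(X;Q^{1/2}X+g)+\tfrac12\operatorname{tr}(Q\Sigma^+)-\lambda^{-1}\log\det Q\Big\}.$$
The information term lies in $[0,\frac12\operatorname{tr}Q\Sigma]$. By (7), $|V|\le C\sqrt n\log n$.

Let $Q$ be a minimizer. Adding $\Delta\succeq0$ to $Q$ amounts to an extra independent observation, which adds at most $\frac12\operatorname{tr}\Delta\Sigma$ to the information. Optimality therefore gives $Q\succeq(\lambda\Sigma^+)^{-1}$. So the observation $\theta$ in (5) can be simulated from $Q^{1/2}X+g$. Scaling $Q$ down does not increase the information, so optimality also gives $\operatorname{tr}(Q\Sigma^+)\le2n/\lambda$.

Now use this $Q$ in each child cell. For a step of any kind, the chain rule gives
$$\mathbb E\,V_{\rm child}\le V-I(\text{child};Q^{1/2}X+g)+\tfrac12\mathbb E\operatorname{tr}\big[Q(\Omega_{\rm child}-\Omega)\big].$$
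The last terms sum to at most $1$ over the whole process. By (5), type I splits have total expected entropy at most $C\sqrt n\log n$.

**Step 4: comparing moments at two times.** Fix a label $(j,\Lambda)$. Let $\sigma_0<\sigma_1<\cdots$ be the times of the splits with this label, set to $\infty$ after the last one. At each of these times the cell is connected and has level at most $\Lambda$.

Condition on the cell at time $\sigma_s$, and fix $s'>s$. Write $Z=Z_{\sigma_s}$, $\tilde Z=Z_{\sigma_{s'}}$ and $\psi=\tilde Z-Z$. Then $\mathbb E\psi=0$ and $\mathbb E\psi\psi^\top\preceq4I$. We claim that every real function $f$ on the cell satisfies
$$\|\mathbb Ef(\tilde Z^{\otimes j}-Z^{\otimes j})\|^2\le C\Gamma\Lambda^{j-2}\|f\|_\infty^2\big(\mathbb E|\psi|^2+\iota\big)+C|\mathbb Ef\psi|^2\Lambda^{j-1}/\Gamma^2. \tag{9}$$

Put $x_0=Z\cdot Z'$, $x_1=\psi\cdot Z'$, $x_2=Z\cdot\psi'$, $x_3=\psi\cdot\psi'$ and $\omega=\max_i|x_i|$. The left side of (9) is the expectation of $ff'$ times
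$$(x_0+x_1+x_2+x_3)^j-(x_0+x_1)^j-(x_0+x_2)^j+x_0^j=jx_0^{j-1}x_3+O\big((x_1^2+x_2^2+x_3^2)\,\omega^{j-2}\big).$$

By (1), the first term contributes
$$j\|\mathbb E[f\psi\otimes Z^{\otimes(j-1)}]\|^2\le2j\big(\Lambda^{j-2}\mathbb Ef^2|\psi|^2+|\mathbb Ef\psi|^2\|T_{j-1}\|^2\big).$$
Here $\|T_{j-1}\|^2\le\Lambda^{j-1}/\Gamma^2$, by (2) and $T_1=0$.

For the remainder, note that $\mathbb E(x_1^2+x_2^2+x_3^2)\le6\,\mathbb E|\psi|^2$. So the event $\omega\le\Gamma^{1/J}\Lambda$ contributes at most $C\Gamma\Lambda^{j-2}\|f\|_\infty^2\mathbb E|\psi|^2$.

By Lemma A.1(c) and convexity, $\mathbb EZ^{\otimes p}$ and $\mathbb E\tilde Z^{\otimes p}$ both have squared norm at most $C_p\Lambda^p$. Since $\mathbb E(\tilde Z\cdot Z')^p=\langle\mathbb E\tilde Z^{\otimes p},\mathbb EZ^{\otimes p}\rangle$, and likewise for the other pairs, $\mathbb E\omega^p\le C_p\Lambda^p$ for even $p$. The complementary event therefore contributes at most $C_p\|f\|_\infty^2\Lambda^j\Gamma^{-(p-j)/J}$. For a large enough constant $p$ this is at most $\|f\|_\infty^2\Lambda^{j-2}\iota$. This proves (9).

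**Step 5: entropy of type II splits.** From now on, $\mathbb E_s$ conditions on time $\sigma_s$. Define
$$\tau_s=\mathbb E_sZ_{\sigma_s}^{\otimes j},\qquad D(s,s')=\mathbb E_s\tau_{s'}-\tau_s,\qquad e(s,s')=\mathbb E[P_{\sigma_s}-P_{\sigma_{s'}}]+2\iota .$$
By (2), $\|\tau_s\|^2\le n\Lambda^{j-2}$. By (8) and (9) with $f=1$,
$$\mathbb E\|D(s,s')\|^2\le C\Gamma\Lambda^{j-2}e(s,s').$$
Let $m$ be a power of two in $[n^8,2n^8]$. By (7), the values of $e$ over any partition of $[0,m]$ into intervals sum to at most $Cn\log n$.

For $a<b<b'$ we have the identity
$$D(a,b)+D(b,b')=D(a,b')+\big[D(b,b')-\mathbb E_aD(b,b')\big].$$
Use it to merge adjacent dyadic intervals. At each of the $\log_2m$ stages the bracketed terms are orthogonal, so their sum has mean square at most $C\Gamma\Lambda^{j-2}n\log n$. Moreover,
$$\sum_{s<m}(\tau_{s+1}-\mathbb E_s\tau_{s+1})=(\tau_m-\mathbb E_0\tau_m)-\Big(\sum_{s<m}D(s,s+1)-D(0,m)\Big).$$
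The left side is a sum of martingale differences. Hence
$$\sum_{s<m}\mathbb E\|\tau_{s+1}-\mathbb E_s\tau_{s+1}\|^2\le C\Gamma\Lambda^{j-2}n\log^3n. \tag{10}$$

Let $\pi_s$ and $f$ be as in (6) for the split at time $\sigma_s$, and put $\pi_s=0$ if $\sigma_s=\infty$. Take $s'=s+1$ in (9). The function $f$ is determined by time $\sigma_{s+1}$ and has mean zero and variance one. So
$$\|\mathbb E_sf\tilde Z^{\otimes j}\|^2\le\mathbb E_s\|\tau_{s+1}-\mathbb E_s\tau_{s+1}\|^2,\qquad|\mathbb E_sf\psi|^2\le4 .$$
The last term of (9) is thus negligible next to the lower bound in (6). Combining (6) and (9) and multiplying by $\pi_s$,
$$\pi_s\le C\log n\left(\frac{\mathbb E_s\|\tau_{s+1}-\mathbb E_s\tau_{s+1}\|^2}{\Lambda^{j-1}}+\frac{\Gamma(\mathbb E_s|\psi|^2+\iota)}{\Lambda}\right).$$
By (8), (10) and $\Lambda\ge\Gamma\sqrt n$, we get $\mathbb E\sum_{s<m}\pi_s\le C\sqrt n\log^4n$.

Later splits are negligible. The entropy of any cell is at most $n$, and $\mathsf H(\pi_s)\ge\pi_s/2$. Since $\pi_s\ge n^{-5}$ at finite times, $\mathbb P(\sigma_m<\infty)\le2n^{-2}$. So $\mathbb E\sum_{s\ge m}\pi_s\le4/n$.

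Finally, $\mathsf H(\pi_s)\le C\pi_s\log n$, and there are $O(\log n)$ labels. Adding the entropies of all steps by the chain rule proves the proposition. ∎

### B.2 Scores with mass near zero

*Proof of Proposition 3.5.* Write $\xi=a+w\cdot Z$, so that $a^2+|w|^2=1$. Put $K=K(r)$ and $\nu=\mathbb E\min(\xi^2,r^2)$, and take $\mathcal G$ from Lemma A.2.

**Step 1: a test function.** Let $\varphi(u)=\mathbb E[\mathbb 1_{\mathcal G}e^{iu\xi}]$. Since $\mathbb P(Z\in\mathcal G,|\xi|\le r)\ge\varepsilon/2$,
$$\int_{-1/r}^{1/r}\varphi(u)\,r(1-r|u|)\,du=\mathbb E\Big[\mathbb 1_{\mathcal G}\Big(\frac{\sin(\xi/2r)}{\xi/2r}\Big)^2\Big]\ge\varepsilon/4 .$$
So $|\varphi|\ge\varepsilon/8$ on a subset of $[-1/r,1/r]$ of measure at least $\varepsilon/(8r)$.

The function $\varphi$ is 1-Lipschitz. We can therefore choose $u_1,\dots,u_{J-1}\in n^{-1}\mathbb Z\cap[-1/r,1/r]$ with $|\varphi(u_l)|\ge\varepsilon/16$, at distance at least $c\varepsilon/r$ from each other and from $u_0=0$. Solve the Vandermonde system
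$$\sum_{l\ge1}c_l\,\varphi(u_l)(iu_l)^k=\mathbb 1\{k=1\},\qquad1\le k<J.$$
Its solution has $\sum_{l\ge1}|c_l|\le A_0r$, where $A_0=\varepsilon^{-C}$.

Put $c_0=-\sum_{l\ge1}c_l$ and $h(s)=\sum_{l\ge0}c_le^{iu_ls}$. Then $h(0)=0$, and $\mathbb E[\mathbb 1_{\mathcal G}h^{(k)}(\xi)]=\mathbb 1\{k=1\}$ for $1\le k<J$. Also
$$|h^{(k)}|\le A_0r^{1-k}\quad(k\ge1),\qquad|h^{(k)}(s)-h^{(k)}(0)|\le2A_0r^{-k}\min(|s|,r)\quad(k\ge0).$$

**Step 2: removing noise.** Suppose we observe $\hat w=w+g/\sqrt K$. Define
$$G_u(\hat w)=\mathbb E_Z\big[\mathbb 1_{\mathcal G}\,Z\,e^{iu\,\hat w\cdot Z+u^2|Z|^2/(2K)}\big],\qquad\tilde w=\hat w-\sum_{l\ge0}c_le^{iu_la}G_{u_l}(\hat w).$$
Let $W_k=\mathbb E[\mathbb 1_{\mathcal G}h^{(k)}(\xi)Z^{\otimes(k+1)}]$, and let $H_k$ be the Hermite tensors. By their generating function, the sum subtracted from $\hat w$ equals $\sum_{k\ge0}W_k[H_k(g)]/(k!\,K^{k/2})$. Orthogonality gives
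$$\mathbb E_g|\tilde w-w|^2=\|W_0\|^2+\frac{\|W_1-I\|^2}{K}+\sum_{k\ge2}\frac{\|W_k\|^2}{k!\,K^k}.$$

The first term is at most $\mathbb E|h(\xi)|^2\le4A_0^2\nu$.

For $1\le k<J$, the choice of $h$ and (1) bound the numerator by
$$\Lambda_0^k\operatorname{Var}\big(\mathbb 1_{\mathcal G}h^{(k)}(\xi)\big)\le CA_0^2\Lambda_0^kr^{-2k}(\nu+r^2/\Lambda_0).$$
Since $Kr^2\ge\Gamma\Lambda_0$ and $K\ge\Gamma$, these terms contribute at most $CA_0^2(\nu+1/\Gamma)$.

For $k\ge J$, Lemma A.2 gives $\|W_k\|^2\le A_0^2r^{2-2k}(k+1)!\,(C\Lambda_0)^{k+1}$. These terms contribute at most $CA_0^2r^2\Lambda_0\Gamma^{-J}\le CA_0^2/\Gamma$.

By Markov's inequality, the following event has probability at least $1/2$: the squared distance from $w$ to the real span of $\hat w$ and the vectors $\operatorname{Re}G_{u_l}(\hat w),\operatorname{Im}G_{u_l}(\hat w)$ is at most $CA_0^2(\nu+1/\Gamma)$.

**Step 3: guessing $\hat w$.** The likelihood ratio of $N(w,I/K)$ with respect to $N(0,I/K)$ has second moment $e^{K|w|^2}\le e^K$. By Cauchy–Schwarz, the same event has probability at least $e^{-K}/4$ when $\hat w\sim N(0,I/K)$.

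Draw $\lceil4ne^K\rceil$ such vectors. For each of them, and each tuple of grid frequencies, take a $1/n$-net of the unit ball of the span above, which has dimension at most $2J+1$. Pair each net point with every intercept in $n^{-1}\mathbb Z\cap[-1,1]$. This list does not depend on $\xi$, has size at most $n^Ce^K\le e^{2K}$, and has the required property. ∎

### B.3 Features

*Proof of Theorem 3.3.*

**Step 1: the algorithm.** We grow a tree whose nodes are regular cells labeled by binary words. The top nodes are the cells that Reg produces from the support of $\mu$, labeled by the empty word.

At a node $\mathcal C$, draw the list of Proposition 3.5 for each scale $r=\Gamma^{i-1/2}\le\sqrt n$, $i=0,1,\dots$. A *filter* consists of a scale $r$, a member $\hat\xi$ of its list, and a power of two $\tau\in[1/n,n]$. Encode filters by a prefix-free code, using at most $CK(r)$ bits. For each filter, apply Reg to $\mathcal C\cap\{|\hat\xi|\le\tau\}$. The resulting cells are children of the node, with the filter's code appended to its word.

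Keep only filters and nodes whose words have at most $L$ bits, and only cells of mass at least $e^{-L}$. Nodes with the same word are disjoint, so there are at most $2^{L+1}e^L$ nodes. Let $\mathcal V$ be spanned by:

- the functions $\mathbb 1_{\mathcal C}\mathbb 1\{\hat\xi>\tau\}$, for each retained filter;
- the functions $\mathbb 1_{\mathcal C}\mathbb 1\{|Z|^2\le n/\varepsilon\}$ times monomials of degree at most $n^{1/2+\eta}$, for each node.

The bounds on dimension and time follow.

**Step 2: one round.** Fix $f=\mathbb 1\{\xi>0\}$ and consider a node of the untruncated tree. Rescale $\xi$ so that $\mathbb E\xi^2=1$ in its cell.

*Case 1: $\mathbb P(|\xi|\le\Gamma^{-1/2})<\varepsilon$.* The event $|Z|^2\le n/\varepsilon$ has probability at least $1-\varepsilon$, and on it $|\xi|\le2\sqrt{n/\varepsilon}$. Consider the ramp that rises from $0$ to $1$ on $[-\Gamma^{-1/2},\Gamma^{-1/2}]$. By Jackson's theorem, on $|\xi|\le2\sqrt{n/\varepsilon}$ it is within $\varepsilon$ of a $[0,1]$-valued polynomial of degree $C\sqrt{n\Gamma}\,\varepsilon^{-3/2}\le n^{1/2+\eta}$. The features of the node thus approximate $f$ with mean error $C\varepsilon$ in the cell, and we stop.

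*Case 2: otherwise.* Put $r_i=\Gamma^{i-1/2}$ and $q_i=\mathbb E\min(\xi^2,r_i^2)+1/\Gamma$. Proposition 3.5 has error $\varepsilon^{-C_1}q_i$ at scale $r_i$. Let $\kappa=100\,\varepsilon^{-C_1-1}\log n$.

We have $q_0\le2/\Gamma$. Regularity gives $\mathbb E\xi^4\le C\Lambda_0$, so $q_i\ge1/2$ once $r_i>\sqrt n$. This happens for some $i\le1/\eta$. If $c$ is small enough then $\kappa^{1/\eta}<\Gamma/4$. Hence some $r=r_i\le\sqrt n$ has $q_{i+1}\ge\kappa q_i$.

Now $q_{i+1}-q_i=\int_r^{\Gamma r}2s\,\mathbb P(|\xi|>s)\,ds$. So some $s\in[r,\Gamma r]$ has $s^2\mathbb P(|\xi|>s)\ge(\kappa-1)q_i/(2\log n)$. Let $\tau$ be the power of two in $(s/4,s/2]$, and let $p=\mathbb P(|\xi|>2\tau)$. Then
$$\varepsilon^{-C_1}q_i\le\varepsilon\tau^2p,\qquad\tau^2p\ge1/\Gamma .$$
The second inequality gives $p\ge1/(\Gamma^3r^2)$. Together with $\tau^4p\le C\Lambda_0$, it also gives $p\ge c/(\Gamma^2\Lambda_0)$. Consequently
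$$K(r)\le C\Gamma^5\sqrt n\,p,\qquad p\ge2/n .$$

Choose the listed $\hat\xi$ from Proposition 3.5. By Chebyshev's inequality, $\mathbb P(|\xi-\hat\xi|>\tau)\le\varepsilon p$. Let the points with $|\hat\xi|>\tau$ *exit* with prediction $\mathbb 1\{\hat\xi>\tau\}$, and continue in the children of this filter.

The exit probability $p'$ is at least $p/2$. The probability of exiting with a wrong prediction is at most $2\varepsilon p'$. The filter uses at most $C\Gamma^5\sqrt n\,p'$ bits, and the split has entropy at most $2p'\log n$.

**Step 3: all rounds.** This process visits at most $2N\le2^{n+1}$ cells. So all its sampling steps succeed with probability at least $1-\varepsilon$, and we condition on this event.

A point exits at most once, so $\mathbb E\sum p'\le1$, where the sum runs over the rounds that the point meets. The total error is therefore at most $C\varepsilon$, and the expected word length is at most $C\Gamma^5\sqrt n$. By Proposition 3.4, the final partition has entropy at most $C\sqrt n\log^6n$.

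By Markov's inequality, a point's path leaves the retained tree with probability at most $C/\Gamma\le\varepsilon$. Predict $0$ for such points. The resulting function is a sum of $[0,1]$-valued members of $\mathcal V$ with disjoint supports, and it has mean error at most $C\varepsilon$. ∎

### B.4 Learning and auditing

*Proof of Theorem 3.1.* Take $\eta=\min(\beta/7,1/20)$ and $c\le\eta$ sufficiently small. Let $D=e^{CkL}=\exp(O(n^{1/2+\beta}))$ and $m=D^2$.

Draw $m$ labeled points and $m$ further points. Apply Theorem 3.3 to the pooled covariates, with accuracy $\varepsilon'=\varepsilon/(Ck)$. Let $\mathcal W$ be the span of all products of at most $k$ members of $\mathcal V$, including the constants. Then $\dim\mathcal W\le D$.

Fix an optimal $f^*\in\mathcal F_k$. The multilinear extension of its outer Boolean function is 1-Lipschitz in each coordinate on $[0,1]^k$. Substituting the approximations of the $k$ halfspaces gives $v^*\in\mathcal W$ with expected pooled $L_1$ distance at most $Ck\varepsilon'$ from $f^*$. By symmetry, the same holds on the labeled half.

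Minimize the empirical $L_1$ loss over $\mathcal W$ on the labeled half, up to an additive $\varepsilon'$. Subgradient descent in an orthonormal basis does this in time $\mathrm{poly}(m)$. Then threshold the minimizer at the empirically best level. A uniformly random threshold in $(0,1)$ has expected error at most the $L_1$ loss. So the expected training error is at most $\mathrm{err}(f^*)+Ck\varepsilon'$.

The thresholded class has VC dimension at most $D$ and depends only on the pooled sample and the coins. Given these, the division into halves is uniformly random. By Sauer's lemma and Hoeffding's inequality, the expected error on the second half exceeds the expected training error by at most $C\sqrt{D\log m/m}$.

Define $h(x)$ by running this procedure with the stored sample and coins, with $x$ in place of the last point. By exchangeability, $\mathbb E\,\mathrm{err}(h)$ equals the expected error on the second half. With suitable constants this is at most $\mathrm{err}(f^*)+\varepsilon/4$.

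Markov's inequality gives $\mathrm{err}(h)\le\mathrm{err}(f^*)+\varepsilon/2$ with probability at least $\varepsilon/6$. Repeat $O(\varepsilon^{-1}\log(2/\delta))$ times and select the best classifier on a fresh validation sample. ∎

*Proof of Corollary 3.2.* Put $\Delta(f)=\mathbb E[f(X)R(Y,X)]$. Assumption 2 gives $|\Delta(f)-\Delta^*(f)|\le\alpha$ for every subgroup $f$.

Draw a new label $\tilde Y\sim\mathrm{Ber}\big((1+R(Y,X))/2\big)$. Then $\mathbb P(f(X)\ne\tilde Y)=\mathbb E\tilde Y-\Delta(f)$. Theorem 3.1 therefore returns $h$ with $\Delta(h)\ge\max_{\mathcal F_k}\Delta-\varepsilon/2$. Let $b$ estimate $\Delta(h)$ to within $\varepsilon/2$ on a fresh sample. Both inequalities follow. ∎
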